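\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\eproof{$\Box$ \medskip}
\newcommand\rs{\hat{\mathbb{C}}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\D{\mathbb{D}}
\newcommand\Ht{\mathbb{H}^3}
\newcommand\T{\mathcal{T}}
\newcommand\MF{\mathcal{MF}}
\newcommand\Sch{\mathcal{S}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\J}{Jac}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Stab}{Stab}

\title{Renormalized volume and the measured foliation at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The measured foliation at infinity of a convex cocompact hyperbolic 3-manifold is related to the renormalized volume as the bending lamination is related to the volume of the convex core. Schlenker asked which foliations occur and whether they determine the manifold. We prove an analogue at infinity of the Bonahon--Otal existence theorem, in which the bound $\pi$ on bending angles is replaced by the sharp bound $\pi\sqrt{3/2}$ on heights of cylinders. We then show that the analogue of Thurston's bending conjecture is false. Along the way we prove that the renormalized volumes of the manifolds with a given conformal boundary form a well-ordered set.
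\end{abstract}

\maketitle

\section{Introduction}

Krasnov and Schlenker \cite{KS} found that the renormalized volume $V_R(N)$ of a convex cocompact hyperbolic 3-manifold $N$ behaves in many ways like the volume $V_C(N)$ of its convex core. Schlenker \cite{Sc13} bounded the difference of the two volumes for quasifuchsian manifolds, and Bridgeman and Canary \cite{BC} did so in general.

The first variation of $V_C$ is governed by the bending lamination, which is now well understood. Bonahon and Otal \cite{BO} and Lecuire \cite{Le} showed that a measured lamination is the bending lamination of a convex cocompact structure when its closed leaves have weight less than $\pi$, it crosses essential annuli, and it gives weight more than $2\pi$ to the boundary of each essential disk. Dular and Schlenker \cite{DS} proved Thurston's conjecture that this structure is unique.

The first variation of $V_R$ is governed by a measured foliation. The Schwarzian derivatives of the maps from the unit disk which uniformize the domain of discontinuity define a holomorphic quadratic differential $\phi_N$ on the conformal boundary. The {\em measured foliation at infinity} of $N$ is the horizontal foliation of $-\phi_N$, with transverse measure $|\im\sqrt{-\phi_N}|$. Schlenker \cite{Sc17} introduced it, and asked which foliations arise in this way and whether they determine $N$. The known results concern quasifuchsian manifolds which are nearly Fuchsian. Choudhury \cite{Ch} and Choudhury--Markovi\'c \cite{CM} showed that sufficiently small multiples of a filling pair of foliations are realized, and that the two foliations of a nearly Fuchsian manifold fill.

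In this paper we treat both questions globally. Let $M$ be a compact orientable 3-manifold with non-empty boundary and non-abelian fundamental group, whose interior has a convex cocompact hyperbolic metric. A measured foliation $F$ on $\partial M$ is {\em realized} if it is the measured foliation at infinity of such a metric. It is {\em doubly incompressible} if there is $\eta>0$ so that $i(\partial A,F)\ge\eta$ for every essential annulus, M\"obius band or disk $A\subset M$. A {\em cylinder} of $F$ is a maximal annulus of closed leaves, and its {\em height} is its transverse measure. We begin with the case of incompressible boundary.

\begin{theorem}\label{main incomp}
Suppose that $\partial M$ is incompressible and $F$ is doubly incompressible. Then $F$ is realized if and only if every cylinder of $F$ has height less than $\pi\sqrt{3/2}$.
\end{theorem}

If $M$ is acylindrical, every $F$ is doubly incompressible, so Theorem \ref{main incomp} is a complete description of the foliations at infinity. If $M=S\times[0,1]$, it applies to every pair $(F_+,F_-)$ which {\em fills}, meaning that no non-zero measured foliation has zero intersection number with both. In particular, every filling pair without closed leaves is realized by a quasifuchsian manifold, whatever its size.

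When the boundary is compressible a second constant appears, in place of Bonahon and Otal's $2\pi$.

\begin{theorem}\label{main comp}
Suppose that $\partial M$ is compressible and $F$ is a doubly incompressible weighted multicurve. If every weight is less than $\pi\sqrt{3/2}$, and $i(\partial D,F)>\pi\sqrt2$ for every essential disk $D$, then $F$ is realized.
\end{theorem}

Here the analogy with the convex core ends, since uniqueness fails.

\begin{theorem}\label{main unique}
If $S$ is a closed surface of sufficiently large genus, then there is a non-empty open set of quasifuchsian structures on $S\times[0,1]$ each of which has the same measured foliations at infinity as some other quasifuchsian structure. These pairs of foliations fill.
\end{theorem}

The existence proofs rest on a version of the J\o rgensen--Thurston theorem for renormalized volume. A {\em filling} of a closed, possibly disconnected, Riemann surface $X$ is a connected convex cocompact hyperbolic 3-manifold together with an identification of its conformal boundary with $X$. Cremaschi, Giovannini and Schlenker \cite{CGS} asked whether there is always a filling of least renormalized volume.

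\begin{theorem}\label{main order}
Let $X$ be a closed Riemann surface whose components have genus at least two. The renormalized volumes of the fillings of $X$ form a well-ordered subset of $\mathbb R$, and each value is taken by only finitely many fillings.
\end{theorem}

The structures which realize $F$ are the critical points of
$$E_F(X)=V_R(X)+\tfrac12\Ext_X(F)$$
on the Teichm\"uller space of $\partial M$, where $\Ext$ denotes extremal length. We show that $E_F$ attains its minimum, although it is usually not proper. A minimizing sequence might escape by pinching a curve or by twisting along one. Section \ref{cylinders} rules out pinching, and this is where both constants arise. Section \ref{filling} deals with twisting. Finally, we exhibit critical points of $E_F$ which are not minima.

Some questions are left open. We do not know whether double incompressibility is necessary when $M$ contains essential annuli, although we show that the foliations of a generic quasifuchsian manifold fill (Lemma \ref{generic}). We do not claim that the conditions in Theorem \ref{main comp} are necessary, and we do not decide uniqueness in low genus.

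\section{Renormalized volume and extremal length}

This section collects known results. Let $N$ be a geometrically finite hyperbolic 3-manifold without rank one cusps, with non-empty conformal boundary $\partial_cN$. Rank two cusps will only occur in connection with Theorem \ref{main order}. Write $\chi=\chi(\partial_cN)$, and let $\rho$ be the Poincar\'e metric. For large $r$, the Epstein surface of $e^r\rho$ bounds a convex submanifold $N_r$, and
$$V_R(N)=\vol(N_r)-\frac12\int_{\partial N_r}H\,dA+\pi r\chi,$$
where $H$ is the average of the principal curvatures (see \cite{KS} or \cite[Section 2]{BC}). The area of $\partial N_r$ has the form $\frac\pi2|\chi|e^{2r}+b+ce^{-2r}$, and its derivative is $2\int H\,dA$. Hence
\begin{equation}\label{VR limit}
V_R(N)=\lim_{r\to\infty}\left(\vol(N_r)-\frac\pi4|\chi|e^{2r}-\pi r|\chi|\right).
\end{equation}

Let $\nu$ be the injectivity radius of the domain of discontinuity. The Kraus--Nehari inequality gives $|\phi_N|\le\frac32\rho^2$ if the boundary is incompressible, and $|\phi_N|\le\frac32\coth^2(\nu/2)\rho^2$ in general (see \cite[Section 2.4]{BBB}).

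\begin{theorem}[Bridgeman--Canary \cite{BC}]\label{BC bounds}
Let $N$ be convex cocompact, with bending lamination of length $L$. If the boundary is incompressible, then $V_C(N)\le V_R(N)+6.89|\chi|$ and $L\le6\pi|\chi|$. Otherwise,
$$V_C(N)\le V_R(N)+|\chi|\left(\frac{205}\nu+202\right)\quad\text{and}\quad L\le|\chi|\left(\frac{807}\nu+771\right).$$
\end{theorem}

Let $V_1(N)$ be the volume of the unit neighborhood of the convex core. The difference $V_1-V_C$ is a fixed linear combination of $|\chi|$ and $L$. So $V_1(N)\le V_R(N)+C$, where $C$ depends only on $\chi$ and a lower bound for $\nu$.

Each point $X$ of the Teichm\"uller space $\T(\partial M)$ determines a convex cocompact structure $M(X)$ on $M$, and all such structures arise in this way. We write $V_R(X)$ and $\phi_X$ for its invariants. The variational formula of Zograf--Takhtajan, Takhtajan--Teo and Krasnov--Schlenker (see \cite{KS,BBB}) says that, for a Beltrami differential $\mu$,
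\begin{equation}\label{dV}
dV_R(\mu)=\re\int_X\phi_X\mu.
\end{equation}

By the Hubbard--Masur theorem \cite{HM}, each $F\in\MF(\partial M)$ is the horizontal foliation of a unique holomorphic quadratic differential $q=q_{X,F}$, which varies continuously with $X$ and $F$, and $\Ext_X(F)=\int|q|$. Gardiner \cite{Ga,GM} showed that $\Ext(F)$ is a $C^1$ function with
\begin{equation}\label{dExt}
d\Ext(F)(\mu)=2\re\int_X q\mu.
\end{equation}
Moreover, by the Dirichlet principle, the deformation $X^\mu$ of $X$ by $\mu$ satisfies
\begin{equation}\label{dirichlet}
\Ext_{X^\mu}(F)\le\int_X\frac{\bigl|1+\mu q/|q|\bigr|^2}{1-|\mu|^2}\,|q|.
\end{equation}
If $\ell_X$ denotes hyperbolic length and $\gamma$ is a simple closed curve, we also have the standard inequalities
\begin{gather}
i(\gamma,F)^2\le\Ext_X(\gamma)\Ext_X(F),\qquad \ell_X(F)^2\le2\pi|\chi|\Ext_X(F),\label{ext ineq}\\
\frac{\pi}{\ell_X(\gamma)}-1\le\frac1{\Ext_X(\gamma)}\le\frac\pi{\ell_X(\gamma)}.\label{maskit}
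\end{gather}

By (\ref{dV}) and (\ref{dExt}), $dE_F$ is represented by $\phi_X+q_{X,F}$. This gives the following form of Schlenker's variational formula \cite{Sc17}.

\begin{lemma}\label{critical}
A point $X$ is critical for $E_F$ if and only if $F$ is the measured foliation at infinity of $M(X)$.
\end{lemma}

The necessity of the height bound follows from the Schwarz lemma.

\begin{lemma}\label{necessary}
If $\partial M$ is incompressible and $F$ is realized, then each cylinder of $F$ has height less than $\pi\sqrt{3/2}$.
\end{lemma}

\begin{proof}
A cylinder of height $h$ is covered by a strip $0<\im z<h$ on which $-\phi_X=dz^2$. The map from the strip to $X$ is not a covering of a component of $X$, so $\rho<\pi/h$ on its middle line. There $1=|\phi_X|\le\frac32\rho^2<\frac32\pi^2/h^2$.
\end{proof}

\section{Long cylinders in the conformal boundary}\label{cylinders}

Suppose that $X$ contains a conformally embedded cylinder $\{0<\im z<m\}/\Z$ with essential core curve $\gamma$. For $\tau=x+iy$ with $y>0$, let $X_\tau$ be obtained by applying to this cylinder the real linear map which fixes $1$ and sends $im$ to $\tau$. Then $X_{im}=X$, the cylinder has modulus $y$ in $X_\tau$, and $X_{\tau+1}$ differs from $X_\tau$ by a Dehn twist about $\gamma$.

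If $\psi(z)dz^2$ is holomorphic on the cylinder, let $\langle\psi\rangle$ be the mean of $\psi$ over a horizontal circle. The variation $d\tau$ has Beltrami coefficient $i\,d\tau/2y$ on the cylinder. So
\begin{equation}\label{dtau}
dV_R=\re\Bigl(\frac i2\langle\phi\rangle\,d\tau\Bigr)\qquad\text{and}\qquad
dE_F=\re\Bigl(\frac i2\langle\phi+q\rangle\,d\tau\Bigr).
\end{equation}

On the strip covering the cylinder, write the Fuchsian and Kleinian developing maps as $e^u$ and $e^v$, normalized so that the holonomy of $\gamma$ has repelling fixed point $0$ and attracting fixed point $\infty$. If $\gamma$ is compressible, the Kleinian holonomy is trivial, and we instead put $0$ and $\infty$ on opposite sides of the image of the cylinder. Then
$$u(z+1)=u(z)+\ell\qquad\text{and}\qquad v(z+1)=v(z)+\lambda,$$
where $\ell=\ell_{X_\tau}(\gamma)\le\pi/y$. If $\gamma$ is compressible, then $\lambda=\pm2\pi i$. Otherwise $\lambda$ is a complex length of $\gamma$, and we set $\omega=2\pi i/\lambda$. This is a holomorphic function of $\tau$. The map $v/\lambda$ embeds the cylinder in the quotient torus $\C/(\Z+\omega\Z)$ of the holonomy, so
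\begin{equation}\label{bers}
\im\omega\ge y\qquad\text{and}\qquad|\lambda|\le2\pi/y.
\end{equation}

The next estimate is a quantitative form of the limiting model used by Bridgeman, Bromberg and Vargas Pallete \cite{BBV}. We write $\Sch$ for the Schwarzian derivative.

\begin{lemma}\label{phi mean}
If $y\ge2$, then $v/\lambda$ is within $O(e^{-y/2})$ of a translation on $|\im z-y/2|\le y/8$, and
$$\langle\phi\rangle=\frac{\ell^2-\lambda^2}2+O(e^{-y/2}).$$
The implied constants are universal.
\end{lemma}

\begin{proof}
The map $v$ is univalent on the strip, so $|v''/v'|$ is at most $4$ divided by the distance to the boundary. The function $v''/v'$ is periodic and its mean lies in $2\pi i\Z$. The mean has modulus at most $8/y<2\pi$, so it vanishes. Since $v''/v'$ is bounded on $|\im z-y/2|\le y/4$, its Fourier expansion shows that it and its derivative are $O(e^{-\pi y/4})$ on $|\im z-y/2|\le y/8$. There $v'=\lambda(1+O(e^{-\pi y/4}))$ and $\Sch v=O(e^{-\pi y/4})$. The same argument applies to $u$, and
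$$\phi=\Sch(e^v)-\Sch(e^u)=\Sch v-\Sch u+\tfrac12\bigl((u')^2-(v')^2\bigr).\qedhere$$
\end{proof}

\begin{lemma}\label{q mean}
Suppose that $i(\gamma,F)=0$ and $\Ext_{X_\tau}(F)\le B$. Let $h$ be the height of the cylinder of $F$ homotopic to $\gamma$, or $0$ if there is none. Then $y^2|\langle q\rangle|\le h^2+o(1)$ as $y\to\infty$, where the error depends only on $B$ and $h$.
\end{lemma}

\begin{proof}
We may assume that $|\langle q\rangle|\ge y^{-3}$. Since $\int|q|\le B$, the Fourier expansion of $q$ shows that $q=\langle q\rangle(1+O(y^3e^{-\sqrt y}))$ at distance at least $\sqrt y$ from the ends of the cylinder. So $\sqrt q$ is single valued there, with period $p=\sqrt{\langle q\rangle}(1+o(1))$. The metric $|q|$ therefore contains a flat cylinder homotopic to $\gamma$, of circumference $|p|$ and height $|p|y(1-o(1))$. As $|\im p|=i(\gamma,F)=0$, this cylinder is horizontal, and its height is at most $h$.
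\end{proof}

For the rest of this section, {\em $M$ and $F$ satisfy the hypotheses of Theorem \ref{main incomp}, including the height bound, or those of Theorem \ref{main comp}.} Constants may depend on $M$ and $F$.

\begin{lemma}\label{sublevel}
The function $E_F$ is bounded below. On each of its sublevel sets, $V_R$, $V_1$ and $\Ext(F)$ are bounded, and the lengths of compressible curves are bounded away from zero.
\end{lemma}

\begin{proof}
If $\partial M$ is incompressible this follows from Theorem \ref{BC bounds}. Suppose it is compressible. Fix $\epsilon>0$ so that the closed geodesics $\gamma_j$ of length less than $\epsilon$ on any $X$ have disjoint standard collars, of moduli $y_j\ge2$. Shrink these collars to modulus $2$, one at a time, to obtain $X'$. By (\ref{dtau}), (\ref{bers}) and Lemma \ref{phi mean}, the derivative $\partial V_R/\partial y$ is $-\pi^2+O(y^{-2})$ if $\gamma_j$ is compressible, and $O(y^{-2})$ if it is not.

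Give $X'$ the metric which is hyperbolic off the cylinders and flat on them. Its area is bounded and its essential curves have length bounded below. So extremal lengths, and hence hyperbolic lengths, on $X'$ are bounded below, and $V_R(X')\ge-C$ by Theorem \ref{BC bounds}. On the other hand, $\Ext_X(F)\ge\sum i(\gamma_j,F)^2y_j$ by the Cauchy--Schwarz inequality in each collar. Therefore
$$E_F(X)\ge\sum_{\gamma_j\ \text{compressible}}\Bigl(\tfrac12i(\gamma_j,F)^2-\pi^2\Bigr)y_j-C'.$$
Intersection numbers of curves with the multicurve $F$ form a discrete set, so the coefficients in this sum are bounded below by a positive constant. Thus $E_F$ is bounded below, and on a sublevel set these $y_j$ are bounded. Theorem \ref{BC bounds} gives the remaining claims.
\end{proof}

We can now show that it never pays to pinch a curve which is disjoint from $F$.

\begin{prop}\label{no pinching}
There is $\epsilon>0$ so that if $E_F(X)\le\inf E_F+\epsilon$ and $\gamma$ is a simple closed curve with $i(\gamma,F)=0$, then $\ell_X(\gamma)\ge\epsilon$.
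\end{prop}

\begin{proof}
Suppose that $X$ and $\gamma$ violate the statement for some small $\epsilon$, and let $B=\inf E_F+1$. By Lemma \ref{sublevel}, $\gamma$ is incompressible. Form the surfaces $X_\tau$ using the Jenkins--Strebel cylinder of $\gamma$, whose modulus $m$ is at least $\pi/\epsilon-1$. This cylinder has maximal modulus in every $X_\tau$, so $\pi/\ell\le y+1$ by (\ref{maskit}).

\medskip\noindent
{\bf Claim:} {\em There are $y_0$ and $C$ so that $\im\omega\le y+C$ whenever $y\ge y_0$ and $E_F(X_\tau)\le B$.}
\medskip

Let $g$ be the holonomy of $\gamma$, let $\Omega$ be the domain of discontinuity, and foliate the torus $\C/(\Z+\omega\Z)$ by horizontal circles. The circles which miss the image of the limit set form open bands in $\Omega/\langle g\rangle$. The core of a band of width $w$ projects to a curve on $X_\tau$ which is homotopic to a geodesic of length at most $\pi/w$.

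Fix a large constant $w_0$ and call a band {\em wide} if its width is at least $w_0$. Suppose there are two wide bands. Join their cores by an annulus in the solid torus $\Ht/\langle g\rangle$ and project it to $M$. The result is not homotopic into $\partial M$ rel boundary, since otherwise the two cores would bound an annulus in $\Omega/\langle g\rangle$ and lie in the same band. Its boundary curves are multiples of simple geodesics of length at most $\pi/w_0$, which are disjoint or equal. The annulus theorem \cite{Ja} gives an embedded essential annulus $A$ with boundary in the collars of these geodesics. By (\ref{ext ineq}), (\ref{maskit}) and Lemma \ref{sublevel}, $i(\partial A,F)=O(w_0^{-1/2})$. For large $w_0$ this contradicts double incompressibility.

If $y$ is large, Lemma \ref{phi mean} provides a wide band whose core is homotopic to $\gamma$. It is the only wide band, and its width is at most $\pi/\ell\le y+1$. A proper root of $g$ would preserve this band and make $\gamma$ a proper power on $X_\tau$, so $g$ is primitive.

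Let $\epsilon_0$ be a small constant, less than the Margulis constant. Consider the tube about the geodesic of $g$ on whose boundary $\gamma$ has flat length $\epsilon_0$. For large $y$ it is embedded in $M(X_\tau)$, the injectivity radius along its boundary is bounded below, and radial projection from $\C/(\Z+\omega\Z)$ to its boundary is uniformly bilipschitz. Points of the limit set project into the convex core. Outside the wide band, the circles which meet the limit set are $w_0$-dense. So the unit neighborhood of the convex core contains at least $c(\im\omega-y-1)$ disjoint embedded balls of definite radius, for some $c>0$. Since $V_1$ is bounded, the claim follows.

\medskip

By (\ref{bers}), $\omega-\tau$ has non-negative imaginary part on the upper half-plane. The Schwarz--Pick lemma then gives
\begin{equation}\label{omega prime}
|\omega'(\tau)-1|\le C/y
\end{equation}
wherever the claim applies.

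We first adjust the twisting. By Lemma \ref{phi mean}, the gradient of $V_R(X_\tau)$ is $O(y^{-2})$ for all $y\ge2$. Joining two points of the line $y=m$ by a path which passes far above it, we see that $V_R$ varies by $O(1/m)$ on this line. The function $\Ext_{X_\tau}(F)$ has period $1$, since $i(\gamma,F)=0$, and it varies by a factor $1+O(1/m)$ over one period. So $E_F\le E_F(X)+O(1/m)\le B$ on the whole line. By (\ref{omega prime}), $\re\omega$ vanishes at some point of the line.

From this point, follow the curve $\re\omega=0$ downward. Enlarge $y_0$ if necessary. As long as $y\ge y_0$ and $E_F\le B$, the curve is a graph $x=x(y)$ with $x'=O(1/y)$, by (\ref{omega prime}). On it $\lambda=2\pi/\im\omega$ is real and at least $2\pi/(y+C)$. By (\ref{dtau}) and Lemmas \ref{phi mean} and \ref{q mean}, along the curve
$$\frac{dE_F}{dy}=\frac{\lambda^2-\ell^2}4-\frac{\re\langle q\rangle}2+O(y^{-3})
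\ge\frac1{2y^2}\left(\frac{3\pi^2}2-h^2-o(1)\right).$$
As $F$ has finitely many cylinders, each of height less than $\pi\sqrt{3/2}$, this is at least $c_0/y^2$ for a constant $c_0>0$, once $y_0$ is large. So $E_F$ decreases as $y$ does, and we may continue to $y=y_0$. We conclude that
$$\inf E_F\le\inf E_F+\epsilon+O(1/m)-c_0\left(\frac1{y_0}-\frac1m\right).$$
This is false when $\epsilon$ is small.
\end{proof}

\section{Dehn filling and renormalized volume}\label{filling}

We show that Dehn filling decreases the renormalized volume when the conformal boundary is held fixed. The proof uses the natural map of Besson, Courtois and Gallot \cite{BCG}. The point is that this map is so close to an isometry near infinity that it does not disturb the renormalization. A related inequality, comparing renormalized volume with simplicial volume, appears in \cite{SC}.

\begin{prop}\label{degree one}
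Let $N'$ be geometrically finite without rank one cusps, and let $N$ be convex cocompact. Suppose that $f:N'\cup\partial_cN'\to N\cup\partial_cN$ is continuous, restricts to a conformal homeomorphism of the non-empty conformal boundaries, and is non-trivial on the fundamental group of each cusp. Then $V_R(N)\le V_R(N')$. If equality holds, then $f|_{\partial_cN'}$ extends to an isometry.
\end{prop}

\begin{proof}
A lift of $f$ restricts to an equivariant, locally conformal map $b:\Omega'\to\Omega$ between the domains of discontinuity, which is a local isometry of Poincar\'e metrics. The set $\Omega'$ has full measure, by Ahlfors' theorem, and $b$ has countable fibers. So if $m_x$ is the visual probability measure from $x\in\Ht$, then $b_*m_x$ has no atoms. Let $\Phi(x)$ be its barycenter. By \cite{BCG}, $\Phi$ is smooth and $|\J\Phi|\le1$, with equality only at points where $d\Phi$ is an isometry. By equivariance, it descends to a map $\Phi:N'\to N$.

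We first show that $\Phi(\partial N'_r)$ lies within $o(e^{-2r})$ of $\partial N_r$. Given $z$ in a compact fundamental set for $\Omega'$, choose upper half-space coordinates so that $z=0$, the density of the Poincar\'e metric has a critical point at $0$, and $b(w)=w+\beta w^3+O(w^4)$. In both source and target the Epstein surface then passes horizontally through $x=(0,t)$, where $t=2e^{-r}/\rho(0)$. The unit vector at $x$ pointing to $w\in\C$, and the visual measure, are
$$e(w)=\frac{(2tw,\ |w|^2-t^2)}{|w|^2+t^2}\qquad\text{and}\qquad dm_x=\frac{t^2\,dA(w)}{\pi(|w|^2+t^2)^2}.$$
Consider
$$G=\int e(b(w))\,dm_x=\int\bigl(e(b(w))-e(w)\bigr)\,dm_x.$$
Fix a small $\delta>0$. On $|w|\ge\delta$, the measure $m_x$ is at most a constant times $t^2$ times spherical measure. The image of spherical measure under $b$ gives uniformly small mass to small disks, and $e$ tends to the vertical vector away from $0$. So this region contributes $o(t^2)$ to $G$. On $|w|<\delta$, the integrand is $O(t|w|^3/(|w|^2+t^2))$, which contributes $O(t^2)$. Its vertical component is
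$$\frac{4t^2|w|^2\re(\beta w^2)+O(t^2|w|^5)}{(|w|^2+t^2)^2}.$$
The first term integrates to zero and the second to $O(t^3)$. Thus $G=O(t^2)$ and its vertical component is $o(t^2)$, uniformly in $z$.

The barycenter minimizes the average of the Busemann functions. This average has gradient $-G$ at $x$, and its Hessian near $x$ is $\frac23I+o(1)$, since $b_*m_x$ converges to the visual measure after rescaling. So $\Phi(x)$ is displaced from $x$ by $\frac32G+o(t^2)$. Its distance from $\partial N_r$ is therefore $o(t^2)$, as asserted.

Next consider a cusp, and an element $p$ of its group whose image $g$ is loxodromic. As $x$ goes out the cusp, $d(x,px)\to0$, so the total variation distance from $b_*m_x$ to its image under $g$ tends to zero. Move $\Phi(x)$ to the origin and pass to a subsequence along which the measures and the fixed points of $g$ converge. A compact set avoiding the limits of the fixed points has arbitrarily many disjoint translates by bounded powers of $g$. So the limit measure is supported on these one or two points. Its center of mass is the origin, so the points are antipodal. Hence $\Phi$ sends deep horospherical tori arbitrarily close to a closed geodesic of $N$.

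Now apply $\Phi$ to $N'_r$ with its cusps truncated. By the two previous steps, it has degree one over a region $N_{r-o(e^{-2r})}$ with an arbitrarily small neighborhood of finitely many closed geodesics removed. Since $\partial N_r$ has area $O(e^{2r})$,
$$\vol(N_r)-o(1)\le\int_{N'_r}|\J\Phi|=\vol(N'_r)-\int_{N'_r}(1-|\J\Phi|).$$
By (\ref{VR limit}), $V_R(N)\le V_R(N')-\int_{N'}(1-|\J\Phi|)$. If the renormalized volumes agree, then $\Phi$ is a local isometry, hence a covering. It has degree one, so it is an isometry, and it extends $f|_{\partial_cN'}$.
\end{proof}

The following is the usual compactness argument of J\o rgensen and Thurston \cite[Section 5.11]{Th}. Continuity of $V_R$ under geometric limits was studied by Vargas Pallete \cite{VP}. We only need semicontinuity.

\begin{lemma}\label{JT}
Let $\{N^n\}$ be a sequence of fillings of $X$ with $V_R(N^n)$ bounded above. After passing to a subsequence, there is a geometrically finite $N^\infty$ with conformal boundary $X$ and no rank one cusps so that
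$$V_R(N^\infty)\le\liminf V_R(N^n),$$
and each $N^n$ is obtained from $N^\infty$ by Dehn filling its cusps, if any, with Margulis tubes. The filling is the identity on $X$.
\end{lemma}

\begin{proof}
The differentials $\phi_{N^n}$ are bounded in terms of the systole of $X$, so we may assume that they converge. For the same reason there is an $r$ for which all the convex submanifolds $N^n_r$ are defined. Outside $N^n_r$ the metric is given, in Epstein's coordinates, by a formula in $\rho$ and $\phi_{N^n}$ (see \cite{KS} and \cite[Section 2]{BBB}). So the ends converge smoothly, the integrals of mean curvature converge, and $\vol(N^n_{r+1})$ is bounded.

Choose a Margulis constant so small that the ends are thick. The thick part of $N^n_r$ is connected and has bounded diameter, by the volume bound. A subsequence therefore converges geometrically to a manifold $N^\infty$ in which the thick part of $N^\infty_r$ is compact, and the thin part consists of tubes and rank two cusps. For large $n$, $N^n$ is obtained by replacing these cusps with tubes. Finally, $\vol(N^\infty_r)\le\liminf\vol(N^n_r)$.
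\end{proof}

\section{Compactness modulo twisting}

Let $\Stab(F)$ be the group of mapping classes of $\partial M$ which preserve each component and preserve $F$. The function $V_R$ is not invariant under this group, but $\Ext(F)$ is.

\begin{prop}\label{mod stab}
Under the hypotheses of Proposition \ref{no pinching}, every minimizing sequence for $E_F$ has a subsequence $\{X_n\}$ for which there are $g_n\in\Stab(F)$ so that $\{g_n^{-1}X_n\}$ converges in $\T(\partial M)$.
\end{prop}

\begin{proof}
By Lemma \ref{sublevel} and (\ref{ext ineq}), $\ell_{X_n}(F)$ is bounded by some $K$.

Suppose first that $F$ is a multicurve. A sufficiently short curve on $X_n$ is disjoint from $F$, by (\ref{ext ineq}), so Proposition \ref{no pinching} bounds the systole of $X_n$ below. By Mumford's theorem, we may assume that $g_n^{-1}X_n$ converges, for some mapping classes $g_n$. The multicurves $g_n^{-1}F$ have bounded length on the limit and the same weights, so along a subsequence they are all equal. Multiplying $g_n$ on the right by a fixed mapping class completes the proof in this case.

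Now suppose that $\partial M$ is incompressible. We show that $\{X_n\}$ is bounded in the Weil--Petersson metric. By Bers' inequality, $F$ has bounded length in $M(X_n)$. A sequence of convex cocompact structures on $M$ in which a doubly incompressible lamination has bounded length is algebraically precompact, by Kim, Lecuire and Ohshika's generalization \cite{KLO} of Thurston's double limit theorem. So there is $L$ such that a fixed pants decomposition $P$, and a Bers pants decomposition $P_n$ of $X_n$, have length less than $L$ in $M(X_n)$ for all $n$.

The number of primitive closed geodesics of length less than $L$ is bounded in terms of $L$ and $V_1$. Indeed, each is the core of a Margulis tube or passes through the thick part of the convex core. By the theory of the characteristic submanifold \cite{Ja}, the number of isotopy classes of simple closed curves on $\partial M$ which are homotopic to powers of a given geodesic is bounded in terms of $M$. So boundedly many simple closed curves on $\partial M$ have length less than $L$ in $M(X_n)$. Brock \cite[Section 4]{Br} showed that, in a Kleinian surface group, the distance in the pants graph between two pants decompositions of length less than $L$ is bounded in terms of $L$, the surface, and the number of such curves. He also showed that the pants graph is quasi-isometric to the Weil--Petersson metric. Applying this to each component of $\partial M$, we see that $\{X_n\}$ is bounded.

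We use the following facts about the Weil--Petersson completion (see \cite{Wo}). It is a CAT(0) space whose points are noded surfaces. Each point has a neighborhood which is compact modulo Dehn twists about its nodes. Length functions are convex along geodesics in Teichm\"uller space.

Let $\mathcal C$ be the closure of $\{X:\ell_X(F)\le K\}$ in the completion. It is convex and $\Stab(F)$-invariant. By the collar lemma, each node $\gamma$ of a point of $\mathcal C$ has $i(\gamma,F)=0$, so the twist about $\gamma$ lies in $\Stab(F)$. The metric quotient $\mathcal C/\Stab(F)$ is thus a complete, locally compact length space, and its bounded sets are precompact by the Hopf--Rinow theorem. So, along a subsequence, $g_n^{-1}X_n$ converges in $\mathcal C$ for some $g_n\in\Stab(F)$. If the limit had a node $\gamma$, then the curves $g_n\gamma$ would contradict Proposition \ref{no pinching}.
\end{proof}

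\section{Quasifuchsian manifolds which are not minima}

In this section $M=S\times[0,1]$. We write $(X,Y)$ for the conformal boundary, $\phi_\pm$ for the two Schwarzian derivatives, and $F_\pm$ for the two foliations at infinity. Our examples come from a local instability near a double zero of $\phi_+$.

\begin{prop}\label{saddle}
If the genus of $S$ is sufficiently large, then there is a quasifuchsian manifold, with foliations at infinity $F=(F_+,F_-)$, at which $E_F$ is not minimal.
\end{prop}

\begin{proof}
We begin with a computation in the unit disk $\D$. Fix $a\in(\frac16,\frac15)$ and let
$$f(z)=z+az^5,\qquad \phi=\Sch f=60az^2+O(z^6).$$
Since $\re f'>0$ on a disk of radius greater than $1$, $f|_\D$ extends to a quasiconformal map of $\rs$ whose Beltrami coefficient $\nu$ has compact support in $\rs\setminus\overline\D$.

Let $k\ge0$ be a smooth radial function supported in $0<|z|<\frac12$, with $\int k\,dA=1$, and set $\kappa=\int|z|^2k^2\,dA$. We can make $\kappa$ as small as we like, by taking $k$ close to a multiple of $|z|^{-2}$ on an annulus of large modulus. For small real $t$, let $h_t:\D\to\D$ and $w_t:\rs\to\rs$ be normalized quasiconformal maps with coefficients $tk$ and $\nu+tk$, where $h_0$ is the identity and $w_0=f$ on $\D$. Let $f_t=w_t\circ h_t^{-1}$ and $\phi_t=\Sch f_t$. Define $\mathcal V$ and $\mathcal D$ by $\mathcal V(0)=0$ and
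$$\mathcal V'(t)=\re\int\phi_t(h_t)\,(\partial h_t)^2\,k\,dA,\qquad
\mathcal D(t)=\int\frac{2t^2k^2|\phi|-2tk\re\phi}{1-t^2k^2}\,dA.$$
These are the expressions given by (\ref{dV}) and (\ref{dirichlet}), with $q=-\phi$, for the changes in $V_R$ and $\Ext(F_+)$.

The integral of $k$ against a holomorphic function is the value of that function at $0$. So $\mathcal V'(0)=0$ and $\mathcal D(t)=O(\kappa)t^2+O(t^3)$.

To find $\mathcal V''(0)$, let $n(z)$ be the integral of $k$ over the disk of radius $|z|$, and let $U=n/\pi z$. Then $\bar\partial U=k$ and $\partial U=k\bar z/z-n/\pi z^2$. Up to infinitesimal M\"obius transformations, which we may ignore, the derivatives at $t=0$ are given on $\D$ by
$$\dot h=U-\frac{z^3}\pi\qquad\text{and}\qquad\dot w=f'U+\frac1\pi\left(\frac1f-\frac{f'}z\right).$$
Indeed, both have the required $\bar\partial$-derivative, the first is tangent to the unit circle, and the second equals $1/\pi f$ near the circle, so that $\dot w\circ f^{-1}$ extends holomorphically to the complement of $f(\D)$. Hence
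$$\dot f=\dot w-f'\dot h=\frac{1-6a}\pi z^3+O(z^7)\qquad\text{and}\qquad\dot\phi(0)=\frac{6(1-6a)}\pi.$$
Now $\mathcal V''(0)=\re\int(\dot\phi+\phi'\dot h+2\phi\,\partial\dot h)k\,dA$, and
$$\phi'\dot h+2\phi\,\partial\dot h=n\,\frac{z\phi'-2\phi}{\pi z^2}-\frac{z^3\phi'+6z^2\phi}\pi+2k\phi\,\frac{\bar z}z.$$
Each of the first two terms is a radial function times a holomorphic function vanishing at $0$, so it contributes nothing. The third contributes $O(\kappa)$. Therefore
$$\mathcal V(t)+\tfrac12\mathcal D(t)=\left(\frac{3(1-6a)}\pi+O(\kappa)\right)t^2+o(t^2).$$
Since $a>\frac16$, we may fix $k$, and then $t$, so that this is negative.

We now transplant the computation. For each large genus choose a surface $X=\D/G$ so that the injectivity radius at $0$ tends to infinity with the genus. The $G$-translates of the supports of $k$ and $\nu$ are then disjoint, so $\nu+sk$ extends to a $G$-invariant Beltrami coefficient. It defines a quasifuchsian manifold $(X_s,Y)$, where $X_s$ is the deformation of $X$ by $sk$ and $Y$ does not depend on $s$. Let $F$ be the pair of foliations at infinity of $(X,Y)$.

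As the genus tends to infinity, the invariant coefficients converge almost everywhere to $sk$ and $\nu+sk$, so the normalized solutions converge uniformly to $h_s$ and $w_s$. On a fixed disk containing the support of $k$, they differ from $h_s$ and $w_s$ by conformal maps. So their derivatives and the Schwarzians converge there as well, with bounds uniform in $s$. By (\ref{dV}) and (\ref{dirichlet}),
$$E_F(X_t,Y)-E_F(X,Y)\le\mathcal V(t)+\tfrac12\mathcal D(t)+o(1),$$
which is negative in large genus.
\end{proof}

In order to apply Theorem \ref{main incomp} to these examples, we need their foliations to fill.

\begin{lemma}\label{generic}
In every genus, $F_+$ and $F_-$ fill on an open dense subset of quasifuchsian space.
\end{lemma}

\begin{proof}
Filling is an open condition, so only density is in question. By Bers' embedding theorem, $(X,Y)\mapsto(X,\phi_+)$ is a real analytic diffeomorphism onto an open subset of the cotangent bundle of $\T(S)$, and similarly for $\phi_-$. Two consequences follow. First, the maps $F_\pm$ are continuous and open. Second, the set $\mathcal P$ on which both $\phi_\pm$ have simple zeros is the complement of a closed set of real codimension two, so it is open, dense and connected. On $\mathcal P$ the period vectors $Z_\pm\in\C^{6g-6}$ of $\sqrt{-\phi_\pm}$ are multivalued real analytic functions.

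Suppose that $F_+$ and $F_-$ fail to fill throughout an open set $W\subset\mathcal P$. On a dense subset of $W$, $F_+$ is uniquely ergodic and has no saddle connections. There $F_-$ is a multiple of $F_+$, so by continuity this holds throughout $W$. Near a foliation without saddle connections, the imaginary parts of the periods are linear coordinates on $\MF(S)$. So there is an invertible linear map $A$ such that $\im Z_-$ is parallel to $A\im Z_+$ on an open subset of $W$. This analytic relation persists under continuation along paths in $\mathcal P$.

Continue it to the manifolds with top data $(X,\epsilon\psi)$, where $(X,\psi)$ ranges over a small ball of differentials with simple zeros and $\epsilon$ is small. As $\epsilon\to0$, $\phi_-/\epsilon$ converges to the mirror image of $-\psi$, by the Ahlfors--Weill formula for the derivative of the Bers embedding. In particular, these manifolds lie in $\mathcal P$. Let $Z$ be the period vector of $\sqrt{-\psi}$. Dividing the relation by $\sqrt\epsilon$ and taking the limit, we find that $\re Z$ is parallel to $A'\im Z$ throughout the ball, for a fixed invertible $A'$. This is impossible, since $\re Z$ and $\im Z$ are independent local coordinates for $(X,\psi)$.
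\end{proof}

\section{Proofs of main results}

We start with Theorem \ref{main order}, since the existence theorems depend on it.

\medskip
{\bf Proof of Theorem \ref{main order}:}
If either assertion fails, there is an infinite sequence $\{N^n\}$ of distinct fillings of $X$ along which $V_R$ is non-increasing. Pass to a subsequence as in Lemma \ref{JT}. Then $V_R(N^\infty)\le V_R(N^n)$ for all $n$. The Dehn filling map $N^\infty\to N^n$ sends each cusp group onto the group of a closed geodesic, so Proposition \ref{degree one} gives the opposite inequality. Equality holds, so every $N^n$ is isometric to $N^\infty$ by a map which is the identity on $X$. This is a contradiction.
\eproof

{\bf Proof of Theorems \ref{main incomp} and \ref{main comp}:}
The height bound in Theorem \ref{main incomp} is necessary by Lemma \ref{necessary}. For the existence statements, it suffices by Lemma \ref{critical} to show that $E_F$ attains its infimum. The infimum is finite by Lemma \ref{sublevel}.

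By Proposition \ref{mod stab}, there are a minimizing sequence $\{X_n\}$ and elements $g_n\in\Stab(F)$ so that $g_n^{-1}X_n$ converges to some $X\in\T(\partial M)$. The Teichm\"uller distance from $X_n$ to $g_nX$ tends to zero. The surfaces on the geodesic joining them have systole bounded below, so their Schwarzians are uniformly bounded. By (\ref{dV}), $V_R(X_n)-V_R(g_nX)\to0$. Also $\Ext_{X_n}(F)\to\Ext_X(F)$. So
$$E_F(g_nX)=V_R(g_nX)+\tfrac12\Ext_X(F)$$
converges to $\inf E_F$.

The manifolds $M(g_nX)$ are all fillings of the same Riemann surface. By Theorem \ref{main order}, one of them has least renormalized volume. The corresponding point $g_nX$ minimizes $E_F$.
\eproof

{\bf Proof of Theorem \ref{main unique}:}
Let $\mathcal U$ be the set of quasifuchsian structures which do not minimize $E_F$, where $F$ is their own pair of foliations at infinity. It is open, since $F$ depends continuously on the structure and $\Ext_X(F)$ is continuous in both variables. In large genus it is non-empty, by Proposition \ref{saddle}. By Lemma \ref{generic}, it has a non-empty open subset on which $F_+$ and $F_-$ fill.

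Take a structure in this subset. Its foliation $F$ is doubly incompressible, because $i(\gamma,F_+)+i(\gamma,F_-)$ is bounded below on simple closed curves, by compactness of the space of projective measured foliations. It satisfies the height bound by Lemma \ref{necessary}. The previous proof shows that $E_F$ has a minimum. By Lemma \ref{critical}, the minimizing structure also has foliation $F$ at infinity. It differs from the given structure, since $E_F$ is smaller there.
\eproof

\end{document}
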